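\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Hc}{\overline{\mathbb{H}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\textup{L}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A van der Corput lemma for the nonlinear Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By van der Corput's lemma, a Fourier multiplier $e^{i\omega}$ with a real polynomial phase of degree at least two maps $\LL^p$ to $\LL^{p'}$, with a bound depending only on the leading term of $\omega$.
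We prove the same for the $\textup{SU}(1,1)$ nonlinear Fourier transform, for every such phase, for potentials of any size, and for all $1\leq p\leq 2$.
The nonlinear Hausdorff--Young inequality is a limiting case, and every flow of the defocusing NLS/mKdV hierarchy obeys dispersive and Strichartz estimates with constants independent of the solution.
The proof combines Suragan's Hilbert space embedding with a valence bound for a nonlinear phase function and a length--area argument.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns oscillatory multipliers for the nonlinear Fourier transform. Its main result, Theorem~\ref{thm:main}, is best explained by first recalling its linear model. Write
\[ \widehat{f}(\xi)=\int_{\R} f(x)e^{-2\pi i x\xi}\dd x, \]
take $p\in[1,2]$, and let $q$ be the conjugate exponent. The Hausdorff--Young inequality bounds $\|\widehat f\|_{\LL^q}$ by $\|f\|_{\LL^p}$, and its optimal constant ${\bf B}_p$ was found by Beckner \cite{B75}. Now let
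\begin{equation}\label{phase}
\omega(\xi)=c\,\xi^d+\text{lower order terms},\qquad c\neq0,\quad d\geq2,
\end{equation}
be a real polynomial, and suppose that $\widehat g=e^{i\omega}\widehat f$. Van der Corput's lemma \cite[Ch.~VIII]{S93} bounds the convolution kernel of this multiplier by $C_d|c|^{-1/d}$, and interpolation with Plancherel's identity gives
\begin{equation}\label{linear}
\|g\|_{\LL^q(\R)}\leq\big(C_d|c|^{-\frac1d}\big)^{\frac2p-1}\|f\|_{\LL^p(\R)}.
\end{equation}
For $d=2$, completing the square shows that \eqref{linear} is the Hausdorff--Young inequality in another form. For general $d$ it is the dispersive estimate for the equation with dispersion relation $\omega$, and the source of its Strichartz estimates.

We turn to the nonlinear setting, in the normalization of Kova\v{c}, Oliveira e Silva, and Rup\v{c}i\'{c} \cite{KOR19}. Given a \emph{potential} $f\in\LL^1(\R)$ and $\xi\in\R$, solve
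\begin{equation}\label{ODE}
\frac{\partial}{\partial x}\begin{bmatrix}a_f(x,\xi)\\ b_f(x,\xi)\end{bmatrix}
=\begin{bmatrix}0&\overline{f(x)}e^{2\pi ix\xi}\\ f(x)e^{-2\pi ix\xi}&0\end{bmatrix}
\begin{bmatrix}a_f(x,\xi)\\ b_f(x,\xi)\end{bmatrix},\qquad
\begin{bmatrix}a_f(-\infty,\xi)\\ b_f(-\infty,\xi)\end{bmatrix}=\begin{bmatrix}1\\0\end{bmatrix}.
\end{equation}
The pair of limits $a_f(\xi)$, $b_f(\xi)$ at $x=+\infty$ is the \emph{nonlinear Fourier transform} of $f$. One has $|a_f|^2-|b_f|^2=1$, and $b_f$ agrees with $\widehat f$ to first order in $f$. We say that a potential $g$ is \emph{obtained from $f$ by the multiplier $e^{i\omega}$} if
\begin{equation}\label{multiplier}
a_g(\xi)=a_f(\xi),\qquad b_g(\xi)=e^{i\omega(\xi)}b_f(\xi),\qquad \xi\in\R.
\end{equation}
Two classical facts explain the interest of this relation.
\begin{itemize}
\item \emph{Inverse scattering}: The map $f\mapsto b_f/a_f$ is a bijection from the Schwartz class onto the Schwartz functions of modulus less than $1$; see \cite{BC84}, \cite{Z98}. So for a Schwartz potential $f$ and a real polynomial $\omega$ there is exactly one Schwartz potential $g$ satisfying \eqref{multiplier}.
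\item \emph{Integrable flows}: Each real polynomial $\omega$ is the dispersion relation of an equation in the defocusing NLS/mKdV hierarchy. A Schwartz solution $f(t)$ of that equation is obtained from $f(0)$ by the multiplier $e^{it\omega}$; see \cite{AKNS74}, \cite{FT87}. The choices $\omega=-(2\pi\xi)^2$ and $\omega=(2\pi\xi)^3$ give, respectively,
\begin{equation}\label{PDE}
i\partial_tf+\partial_x^2f=2|f|^2f\qquad\text{and}\qquad \partial_tf+\partial_x^3f=6|f|^2\partial_xf.
\end{equation}
\end{itemize}

The nonlinear Hausdorff--Young inequality,
\begin{equation}\label{nonlinHY}
\big\|(\log|a_f|^2)^{\frac12}\big\|_{\LL^q(\R)}\leq K_p\|f\|_{\LL^p(\R)},
\end{equation}
goes back to Christ and Kiselev \cite{CK01}. Muscalu, Tao, and Thiele \cite{MTT03} asked whether $K_p$ stays bounded as $p\to2$. The paper \cite{KOR19} obtained the constant ${\bf B}_p$, and slightly better, for a class of small potentials, and Suragan \cite{S26} recently proved \eqref{nonlinHY} with $K_p=1$ for all potentials.

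Less is known about the nonlinear version of \eqref{linear}. It does not follow from \eqref{nonlinHY}, since there is no way to complete the square. Nor is it a perturbation of the linear estimate: for the equations \eqref{PDE} the cubic term is not negligible at large times, even for small data. The steepest descent method of Deift and Zhou \cite{DZ93}, \cite{DZ03}, extended to general phases by Do \cite{D11}, gives precise asymptotics as $t\to\infty$. Its estimates depend on the smoothness of $b_f/a_f$ and on the distance of $\sup|b_f/a_f|$ from $1$. Hayashi and Naumkin \cite{HN98}, \cite{HN99} obtained the linear rate of decay without integrability of the equation, for small data in weighted spaces. For data without weights, Ifrim and Tataru \cite{IT23} proved the global $\LL^6_{t,x}$ Strichartz estimate for the first equation in \eqref{PDE}, for arbitrary $\LL^2$ data. Further global bounds of $\LL^6$ type are in \cite{IT24}, for small data and more general dispersion relations, and in \cite{IMT26}, at lower regularity.

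We show that \eqref{linear} holds in the nonlinear setting exactly as stated.

\begin{theorem}\label{thm:main}
For every $d\geq2$ there is a constant $C_d<\infty$ with the following property. Let $\omega$ be a real polynomial as in \eqref{phase}, and let $f,g\in\LL^1(\R)$ satisfy \eqref{multiplier}. Then, for all $p\in[1,2]$ and $q=\frac{p}{p-1}$,
\begin{equation}\label{mainineq}
\|g\|_{\LL^q(\R)}\leq\big(C_d|c|^{-\frac1d}\big)^{\frac2p-1}\|f\|_{\LL^p(\R)}.
\end{equation}
\end{theorem}

The same proof yields Strichartz estimates, in which the lower order terms may depend on time in any way.

\begin{theorem}\label{thm:str}
Let $d\geq2$, $c\neq0$, and $f\in\LL^1(\R)\cap\LL^2(\R)$. For $t\in\R$, let $\omega_t(\xi)=ct\,\xi^d+\cdots$ be a real polynomial of degree at most $d$, and let $f_t\in\LL^1(\R)\cap\LL^2(\R)$ be obtained from $f$ by the multiplier $e^{i\omega_t}$. Assume that $\omega_t$ and $f_t$ depend measurably on $t$. If $r,s\in[2,\infty]$ and $\frac dr+\frac1s=\frac12$, then
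\begin{equation}\label{strichartz}
\|f_t(x)\|_{\LL^r_t\LL^s_x(\R\times\R)}\leq C_d\,|c|^{-\frac1r}\|f\|_{\LL^2(\R)}.
\end{equation}
\end{theorem}

\noindent Some comments on these statements are in order.
\begin{itemize}
\item No smallness, smoothness, or weight is assumed, and the constants depend neither on the potential nor on the lower order coefficients. The power of $|c|$ is forced by the dilation symmetry. The defocusing sign is essential, as solitons show.

\item Every Schwartz solution of an equation of order $d$ in the hierarchy satisfies
\[ \|f(t)\|_{\LL^\infty}\leq C_d|ct|^{-\frac1d}\|f(0)\|_{\LL^1},\qquad \|f\|_{\LL^{2d}_t\LL^\infty_x}+\|f\|_{\LL^{2d+2}_{t,x}}\lesssim_{c,d}\|f(0)\|_{\LL^2}. \]
This covers both equations in \eqref{PDE}, the Hirota equation, and all higher flows. The only overlap with the works cited above is the $\LL^6_{t,x}$ bound of \cite{IT23}, which is the case $d=2$, $r=s=6$.

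\item Since the constants are uniform, the estimates pass to limits of Schwartz solutions. For instance, both equations in \eqref{PDE} are globally well posed in $H^\sigma(\R)$ for $\sigma>-\frac12$ by \cite{HKV24}. So for them \eqref{mainineq} holds for all data in $\LL^p$ with $1<p\leq2$, and \eqref{strichartz} holds for all data in $\LL^2$.

\item Inequality \eqref{nonlinHY} is a limiting case. For Schwartz solutions of the first equation in \eqref{PDE}, the asymptotics of \cite{DZ03} give $4\pi t\,|f(t,4\pi t\xi)|^2\to\log|a_{f(0)}(\xi)|^2$ as $t\to\infty$. By Fatou's lemma, \eqref{mainineq} then implies \eqref{nonlinHY} with $K_p$ bounded uniformly in $p$.

\item Our constants are not sharp, and we do not decide whether \eqref{nonlinHY} holds with $K_p={\bf B}_p$. The proof uses analyticity of $\omega$, and we do not know whether \eqref{mainineq} holds for every smooth phase with $|\omega^{(d)}|\geq|c|$.
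\end{itemize}

Here is an outline of the proof. In \S\ref{sec:reduction} we write $g$ as the image of $f$ under a linear operator that depends on both potentials. This step is a continuous version of Suragan's argument \cite{S26}, and the idea is his. The kernel of the operator is $\int A(\xi)^{-2}\dd\xi$, where $A$ is an entry of an $\textup{SU}(1,1)$ matrix connecting the two potentials. The rest of the paper bounds this oscillatory integral, although no derivative of $A$ is under control.

In \S\ref{sec:close} we introduce a holomorphic phase $W$, which may be very far from a polynomial. Nevertheless, certain modifications of $W$ take values on a lattice of vertical lines only as often as a real polynomial of degree $d$ does. This exact count replaces the hypothesis on the $d$-th derivative. It shows that there are boundedly many stationary values, and it gives a sublevel set estimate which handles the frequencies close to them. In \S\ref{sec:far} we treat the remaining frequencies with Green's formula. The lemmata are proved in \S\ref{sec:proofs}. They use Nevanlinna's counting function and the length--area method \cite{A73}, and the geometry behind them resembles that of the comb domains of Marchenko and Ostrovskii \cite{MO75}.

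\smallskip
\noindent{\bf Notation.}
We write $X\lesssim X'$ if $X\leq CX'$ with a constant $C$ depending only on $d$. The open upper half-plane is $\Hp$, its points are $z=\xi+i\eta$, and area measure is ${\rm d}\mathcal A$. The open unit disc is $\D$. Components of subsets of $\Hc$ refer to the relative topology. Solutions of holomorphic equations are counted with multiplicity. Inner products are linear in the first argument.

\section{First reduction}\label{sec:reduction}

We begin with standard facts about \eqref{ODE}. For $f\in\LL^1(\R)$ and $z\in\Hc$, let $u_f(x,z)$ and $v_f(x,z)$ solve
\begin{align*}
\partial_xu_f&=f+2\pi izu_f-\overline fu_f^2, & u_f(-\infty,z)&=0,\\
\partial_xv_f&=\overline f-2\pi izv_f-fv_f^2, & v_f(+\infty,z)&=0.
\end{align*}
Since $\im z\geq0$, we have $\partial_x|u_f|\leq|f|(1-|u_f|^2)$ and $-\partial_x|v_f|\leq|f|(1-|v_f|^2)$. Hence
\begin{equation}\label{weyl}
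|u_f|,\ |v_f|\leq\tanh\|f\|_{\LL^1}<1.
\end{equation}
Both functions are continuous in $z\in\Hc$ and holomorphic in $\Hp$, and so are
\begin{equation}\label{defa}
a_f(x,z)=\exp\Big(\int_{-\infty}^x\overline fu_f\Big),\qquad \widetilde a_f(x,z)=\exp\Big(-\int_x^{\infty}fv_f\Big).
\end{equation}
For real $z=\xi$, the first formula agrees with \eqref{ODE}. Indeed, if
\[ M_f(x,\xi)=\begin{bmatrix}a_f(x,\xi)&\overline{b_f(x,\xi)}\\ b_f(x,\xi)&\overline{a_f(x,\xi)}\end{bmatrix}\in\textup{SU}(1,1) \]
is the fundamental matrix, then
\begin{equation}\label{jost}
M_f\begin{bmatrix}1\\0\end{bmatrix}=a_f\begin{bmatrix}1\\e^{-2\pi ix\xi}u_f\end{bmatrix},\qquad
M_f\begin{bmatrix}-\overline{b_f(\xi)}\\a_f(\xi)\end{bmatrix}=\widetilde a_f\begin{bmatrix}e^{2\pi ix\xi}v_f\\1\end{bmatrix}.
\end{equation}
In each identity both sides solve the system in \eqref{ODE}, with the same limit at $-\infty$ in the first case and at $+\infty$ in the second.

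Put $\varrho_f=b_f/\overline{a_f}$. Then $1-|\varrho_f|^2=|a_f|^{-2}$ and $\partial_x\varrho_f=fe^{-2\pi ix\xi}\,\overline{a_f}^{\,-2}$. Define unit vectors in $\ell^2$ and a linear operator by
\[ E_f(x,\xi)=\frac{e^{-2\pi ix\xi}}{\overline{a_f(x,\xi)}^{\,2}}\Big(\sqrt n\,\varrho_f(x,\xi)^{n-1}\Big)_{n\geq1},\qquad T_f\varphi(\xi)=\int_\R\varphi(x)E_f(x,\xi)\dd x. \]
The formula for $\partial_x\varrho_f$ gives $T_ff=(\varrho_f(+\infty,\xi)^n/\sqrt n)_{n\geq1}$. Therefore \eqref{multiplier} implies
\begin{equation}\label{intertwine}
T_gg=\Omega\,T_ff,\qquad \Omega(\xi)=\operatorname{diag}\big(e^{in\omega(\xi)}\big)_{n\geq1}.
\end{equation}

Let $\Lambda(t)=\operatorname{diag}(e^{-it/2},e^{it/2})$. For $x,y,\xi\in\R$, consider the $\textup{SU}(1,1)$ matrix
\begin{equation}\label{defG}
G(\xi)=\Lambda(2\pi x\xi)\,M_g(x,\xi)\,\Lambda(\omega(\xi))\,M_f(y,\xi)^{-1}\Lambda(-2\pi y\xi).
\end{equation}
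With $\theta(\xi)=\omega(\xi)+2\pi(x-y)\xi$, its upper left entry is
\[ A(\xi)=e^{-i\theta(\xi)/2}\,a_g(x,\xi)\,\overline{a_f(y,\xi)}\,\big(1-e^{i\omega(\xi)}\varrho_f(y,\xi)\overline{\varrho_g(x,\xi)}\big). \]
Summing the series $\sum_{n\geq1} n\zeta^{n-1}=(1-\zeta)^{-2}$, we find $\langle\Omega E_f(y,\xi),E_g(x,\xi)\rangle=A(\xi)^{-2}$. So, for $\varphi,\psi\in\LL^1(\R)$ and $Y>0$,
\[ \mathcal B_Y(\varphi,\psi):=\int_\R\langle\Omega T_f\varphi,T_g\psi\rangle\,e^{-\xi^2/Y^2}\dd\xi=\iint_{\R^2}K_Y(x,y)\varphi(y)\overline{\psi(x)}\dd y\dd x, \]
where
\[ K_Y(x,y)=\int_\R A(\xi)^{-2}e^{-\xi^2/Y^2}\dd\xi. \]

\begin{lemma}\label{lm:plancherel}
Let $f\in\LL^1(\R)$. If $\varphi,\psi\in\LL^1\cap\LL^2$, or if $\varphi\in\LL^1$ and $\psi\in C_c(\R)$, then
\[ \lim_{Y\to\infty}\int_\R\langle T_f\varphi,T_f\psi\rangle\,e^{-\xi^2/Y^2}\dd\xi=\int_\R\varphi\overline\psi. \]
In particular, $\|T_f\varphi\|_{\LL^2(\R;\ell^2)}=\|\varphi\|_{\LL^2}$ for $\varphi\in\LL^1\cap\LL^2$.
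\end{lemma}

\begin{proof}
Take $g=f$ and $\omega=0$ above. For $x>y$ we have $A^{-2}=e^{2\pi i(x-y)\xi}a^{-2}$, where $a$ belongs to the potential $f\one_{[y,x]}$. By \eqref{weyl} and \eqref{defa}, $a^{-2}$ extends holomorphically to $\Hp$, with $|a^{-2}-1|\leq\exp(2\int_y^x|f|)-1$. Moving the contour to $\eta=\pi Y^2(x-y)$ gives
\[ K_Y(x,y)=\sqrt\pi\,Ye^{-\pi^2Y^2(x-y)^2}\big(1+\epsilon_Y(x,y)\big),\qquad|\epsilon_Y(x,y)|\leq\exp\Big(2\Big|\int_y^x|f|\Big|\Big)-1. \]
The same holds for $x<y$, since $K_Y$ is Hermitian. The bound on $\epsilon_Y$ is bounded, and it tends to $0$ uniformly as $x-y\to0$. So $K_Y$ is an approximate identity.
\end{proof}

Both theorems follow from the next estimate.

\begin{proposition}\label{prop:kernel}
Under the assumptions of Theorem~\ref{thm:main}, there is $Y_0=Y_0(d)$ such that $|K_Y(x,y)|\lesssim|c|^{-1/d}$ for all $x,y\in\R$ and all $Y\geq Y_0|c|^{-1/d}$.
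\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $Y$, Proposition~\ref{prop:kernel} bounds $\mathcal B_Y$ on $\LL^1\times\LL^1$ by $C_d|c|^{-1/d}$, and Lemma~\ref{lm:plancherel} bounds it on $\LL^2\times\LL^2$ by $1$. By the Riesz--Thorin theorem,
\[ |\mathcal B_Y(f,\psi)|\leq\big(C_d|c|^{-\frac1d}\big)^{\frac2p-1}\|f\|_{\LL^p}\|\psi\|_{\LL^p},\qquad\psi\in C_c(\R). \]
By \eqref{intertwine} and Lemma~\ref{lm:plancherel} applied to $g$, we have $\mathcal B_Y(f,\psi)\to\int g\overline\psi$ as $Y\to\infty$. Duality gives \eqref{mainineq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:str}]
Let $\Omega_t$ correspond to $\omega_t$. By \eqref{intertwine} and Lemma~\ref{lm:plancherel}, $\|f_t\|_{\LL^2}=\|f\|_{\LL^2}$. So by H\"older's inequality it suffices to treat $(r,s)=(2d,\infty)$. Let $\psi_t(x)$ be bounded, measurable, and compactly supported in $(t,x)$, and set $H_t=\Omega_t^{-1}T_{f_t}\psi_t\in\LL^2(\R;\ell^2)$. Then $\int f_t\overline{\psi_t}=\langle T_ff,H_t\rangle$. The potential $f_t$ is obtained from $f_{t'}$ by a multiplier whose phase has leading coefficient $c(t-t')$. Letting $Y\to\infty$ in Proposition~\ref{prop:kernel}, we get
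\[ |\langle H_{t'},H_t\rangle|\lesssim|c(t-t')|^{-\frac1d}\|\psi_{t'}\|_{\LL^1}\|\psi_t\|_{\LL^1}. \]
The Hardy--Littlewood--Sobolev inequality now yields
\[ \Big|\iint f_t\overline{\psi_t}\dd x\dd t\Big|\leq\|f\|_{\LL^2}\Big\|\int H_t\dd t\Big\|_{\LL^2(\R;\ell^2)}\lesssim|c|^{-\frac1{2d}}\|f\|_{\LL^2}\|\psi\|_{\LL^{(2d)'}_t\LL^1_x}, \]
and the claim follows by duality.
\end{proof}

Replacing $f$ and $g$ by $\lambda^{-1}f(\cdot/\lambda)$ and $\lambda^{-1}g(\cdot/\lambda)$ changes $\omega(\xi)$ into $\omega(\lambda\xi)$, and $K_Y(x,y)$ into $\lambda^{-1}K_{\lambda Y}(x/\lambda,y/\lambda)$. So it is enough to prove Proposition~\ref{prop:kernel} for $|c|=1$. From now on we assume this and fix $x,y$. Thus $\theta$ is a real polynomial of degree $d$ with leading coefficient $\pm1$.

\section{Close to the stationary values}\label{sec:close}

When $f=g=0$ we have $A^{-2}=e^{i\theta}$, and one proves van der Corput's lemma by setting aside the frequencies at which $\theta$ is close to a critical value. We first need substitutes for the phase and for its critical values.

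For $z\in\Hc$, write $u_0=u_f(y,z)$, $v_0=v_f(y,z)$, $u_1=u_g(x,z)$, $v_1=v_g(x,z)$, and
\[ \lambda_-=e^{-i\theta(z)/2}\,\frac{a_g(x,z)}{a_f(y,z)},\qquad\lambda_+=e^{i\theta(z)/2}\,\frac{\widetilde a_g(x,z)}{\widetilde a_f(y,z)}. \]
For real $z$, it follows from \eqref{multiplier}, \eqref{jost}, and \eqref{defG} that
\begin{equation}\label{eigen}
G\begin{bmatrix}1\\u_0\end{bmatrix}=\lambda_-\begin{bmatrix}1\\u_1\end{bmatrix},\qquad G\begin{bmatrix}v_0\\1\end{bmatrix}=\lambda_+\begin{bmatrix}v_1\\1\end{bmatrix}.
\end{equation}
This is where the relation between $f$ and $g$ enters. Since $u_0v_0\neq1$, the identities \eqref{eigen} define a continuous extension of $G$ to $\Hc$, holomorphic in $\Hp$. Its determinant is $1$ on $\R$, hence everywhere. We write
\[ G=\begin{bmatrix}A&B\\B^\#&A^\#\end{bmatrix},\qquad\gamma_z(\zeta)=\frac{B^\#(z)+A^\#(z)\zeta}{A(z)+B(z)\zeta}. \]
For real $z$ we have $A^\#=\overline A$ and $B^\#=\overline B$, and $\gamma_z$ is an automorphism of $\D$.

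By \eqref{weyl} and \eqref{defa}, there is a function $W$, continuous on $\Hc$ and holomorphic in $\Hp$, such that
\begin{equation}\label{defW}
e^{iW}=\lambda_+/\lambda_-,\qquad|W-\theta|\leq\|f\|_{\LL^1}+\|g\|_{\LL^1}.
\end{equation}
This is the \emph{nonlinear phase}. We write $W=P+ih$ with $P,h$ real. The bound in \eqref{defW} will be used only qualitatively. Let
\[ \mathcal Z=\{z\in\Hp:\gamma_z(\partial\D)\cap\partial\D\neq\emptyset\}. \]
We call $t\in\R$ a \emph{stationary value} if some component of $\{z\in\Hc:|P(z)-t|<100\}$ meets both $\R$ and $\mathcal Z$. Let $S$ be the closure of the set of stationary values. Finally, let $\mathcal V$ be the set of all $z\in\Hc$ with $P(z)\notin S$ that can be joined to $\R$ by a path along which $|P-P(z)|<100$. By definition, $\mathcal V$ is disjoint from $\mathcal Z$ and contains every real point with $P\notin S$.

We need three lemmata, which are proved in \S\ref{sec:proofs}. The first says that the integrand can be continued off the real line as long as we avoid $\mathcal Z$.

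\begin{lemma}\label{lm:size}
The set $\Hp\setminus\mathcal Z$ is the disjoint union of the open sets
\[ \mathcal O_+=\{z\in\Hp:\gamma_z(\overline\D)\subset\D\},\qquad\mathcal O_-=\{z\in\Hp:\gamma_z^{-1}(\overline\D)\subset\D\}. \]
We have $|A|^{-2}\leq9e^{-|h|}$ on $\mathcal O_+\cup\R$, and $|A^\#|^{-2}\leq9e^{-|h|}$ on $\mathcal O_-$.
\end{lemma}

The second says that stationary values are scarce.

\begin{lemma}\label{lm:few}
The set $S$ is contained in a union of at most $d^2$ intervals of length $520$.
\end{lemma}

The third contains all the quantitative information about $W$.

\begin{lemma}\label{lm:sublevel}
The set $\mathcal V$ is a union of components of $\{z\in\Hc:P(z)\notin S\}$, and
\begin{equation}\label{height}
\eta\lesssim(1+|h(z)|)^{\frac1d},\qquad z=\xi+i\eta\in\mathcal V.
\end{equation}
For every interval $I\subset\R$ of length $1$,
\begin{equation}\label{sublevel}
\int_{\R\cap\{P\in I\}}e^{-|h|/4}\dd\xi+\iint_{\mathcal V\cap\{P\in I\}}e^{-|h|/4}\,|W'|^2\,\eta\dd\mathcal A\lesssim1.
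\end{equation}
\end{lemma}

Let $J=\{t\in\R:\operatorname{dist}(t,S)\leq5\}$. By Lemma~\ref{lm:few}, it is covered by $\lesssim1$ unit intervals, so \eqref{sublevel} also holds with $J$ in place of $I$. Let $\Psi$ and $\Psi_1$ be the convolutions of the indicator functions of
\[ \{\operatorname{dist}(\cdot,S)>3\}\qquad\text{and}\qquad\{2\leq\operatorname{dist}(\cdot,S)\leq4\} \]
with a fixed smooth probability density supported in $[-\frac12,\frac12]$. Both vanish near $S$, and their first two derivatives are $\lesssim1$. Moreover, $\Psi=1$ outside $J$, while $\Psi_1$ is supported in $J$ and equals $1$ on the support of $\Psi'$.

The frequencies close to the stationary values need no cancellation. By Lemma~\ref{lm:size} and \eqref{sublevel},
\begin{equation}\label{close}
\Big|\int_\R\big(1-\Psi(P)\big)A^{-2}e^{-\xi^2/Y^2}\dd\xi\Big|\leq9\int_{\R\cap\{P\in J\}}e^{-|h|}\dd\xi\lesssim1.
\end{equation}

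\section{Far from the stationary values}\label{sec:far}

It remains to show that
\begin{equation}\label{far}
\Big|\int_\R\Psi(P)A^{-2}e^{-\xi^2/Y^2}\dd\xi\Big|\lesssim1,\qquad Y\geq Y_0.
\end{equation}
We use Green's formula in the following form. Let $\Xi$ be real valued, continuous on $\Hc$, twice continuously differentiable in $\Hp$, and $O((1+|z|)^{-2})$. If the negative part of $\eta\,\Delta\Xi$ is integrable, then
\begin{equation}\label{green}
\int_\R\Xi\dd\xi=\iint_\Hp\eta\,\Delta\Xi\dd\mathcal A.
\end{equation}
To see this, take a smooth radial nonincreasing cutoff $\kappa$ equal to $1$ near $0$, and apply Green's identity on $\{\eta>\delta\}$ to $\Xi$ and $(\eta-\delta)\kappa(z/R)$. The term containing derivatives of $\kappa$ is $O(1/R)$. Then let $R\to\infty$ and $\delta\to0$.

Define
\[ F=A^{-2}e^{-z^2/Y^2}\ \text{ on }\mathcal O_+\cup\R,\qquad F=\overline{(A^\#)^{-2}e^{-z^2/Y^2}}\ \text{ on }\mathcal O_-. \]
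By Lemma~\ref{lm:size}, $F$ is harmonic in $\mathcal V\cap\Hp$. It is continuous on $\mathcal V$, because the two formulas agree on $\R$. Since $d\geq2$, estimate \eqref{height} gives $\eta^2\lesssim1+|h|$ on $\mathcal V$. So, if $Y_0$ is large enough and $Y\geq Y_0$, then
\begin{equation}\label{Fbound}
|F|\leq9e^{-|h|}e^{2\eta^2/Y^2}e^{-|z|^2/Y^2}\lesssim e^{-|h|/2}e^{-|z|^2/Y^2}\qquad\text{on }\mathcal V.
\end{equation}
Below we extend functions from $\mathcal V$ to $\Hc$ by zero. Each of them has a factor $\Psi(P)$ or $\Psi_1(P)$, which vanishes when $P$ is near $S$. By the first assertion of Lemma~\ref{lm:sublevel}, the extensions are continuous on $\Hc$ and smooth in $\Hp$.

We first estimate $\nabla F$. Put $\chi=\Psi_1(P)\cosh(h/8)$ on $\mathcal V$. As $\chi$ is a function of the holomorphic function $W$, we have
\[ |\nabla\chi|^2+|\Delta(\chi^2)|\lesssim e^{|h|/4}\,|W'|^2\,\one_{\{P\in J\}}. \]
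Using $\Delta|F|^2=2|\nabla F|^2$ and \eqref{Fbound}, we obtain on $\mathcal V\cap\Hp$
\begin{align*}
\Delta\big(\chi^2|F|^2\big)&\geq2\chi^2|\nabla F|^2-8\chi|\nabla\chi||F||\nabla F|-|F|^2|\Delta(\chi^2)|\\
&\geq\chi^2|\nabla F|^2-Ce^{-|h|/4}\,|W'|^2\,\one_{\{P\in J\}},
\end{align*}
with $C\lesssim1$. By \eqref{Fbound} and \eqref{sublevel}, formula \eqref{green} applies to $\Xi=\chi^2|F|^2$, and $\int_\R\Xi\dd\xi\lesssim1$. Consequently,
\begin{equation}\label{energy}
\iint_{\mathcal V}\chi^2|\nabla F|^2\,\eta\dd\mathcal A\lesssim1.
\end{equation}

Now take $\Xi=\Psi(P)F$ on $\mathcal V$. Its integral over $\R$ is the one in \eqref{far}. Since $P$ and $F$ are harmonic, and $\chi^2\geq\frac14e^{|h|/4}$ wherever $P$ lies in the support of $\Psi'$,
\begin{align*}
|\Delta\Xi|&\leq|\Psi''(P)||W'|^2|F|+2|\Psi'(P)||W'||\nabla F|\\
&\lesssim e^{-|h|/4}\,|W'|^2\,\one_{\{P\in J\}}+\chi^2|\nabla F|^2.
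\end{align*}
Applying \eqref{green} to the real and imaginary parts of $\Xi$, and using \eqref{sublevel} and \eqref{energy}, we get \eqref{far}. Together with \eqref{close}, this proves Proposition~\ref{prop:kernel}, given the three lemmata.

\section{Proofs of lemmata}\label{sec:proofs}

We use the vectors in \eqref{eigen} to put coordinates on the Riemann sphere. For $j=0,1$ and $z\in\Hc$, let
\[ \mu_j(\zeta)=\frac{\zeta-u_j}{1-v_j\zeta}. \]
This is the quotient of the second and the first coefficient in the expansion of $[1\;\,\zeta]^T$ in the basis $[1\;\,u_j]^T$, $[v_j\;\,1]^T$. So \eqref{eigen} says that
\begin{equation}\label{conjugacy}
\mu_1(\gamma_z(\zeta))=e^{iW(z)}\mu_0(\zeta).
\end{equation}
By \eqref{weyl}, each $\mu_j(\D)$ is a bounded disc containing the origin.

\begin{proof}[Proof of Lemma~\ref{lm:size}]
The sets $\mathcal O_\pm$ are clearly open, disjoint, and contained in $\Hp\setminus\mathcal Z$. If $z\in\Hp\setminus\mathcal Z$, then the discs $\mu_1(\gamma_z(\D))=e^{iW}\mu_0(\D)$ and $\mu_1(\D)$ have disjoint boundaries. Both contain $0$, so they are nested, and $z\in\mathcal O_+\cup\mathcal O_-$.

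Let $z\in\mathcal O_+\cup\R$, so that $\gamma_z(\overline\D)\subseteq\overline\D$. Then $|B|\leq|A|$ and $|B^\#|\leq|A|$. Schwarz's lemma gives $|A|^{-2}=|\gamma_z'(0)|\leq1$, and hence $|A^\#|=|1+BB^\#|/|A|\leq2|A|$. From \eqref{eigen} we read off
\[ \lambda_-=A+Bu_0,\quad\lambda_+=A^\#+B^\#v_0,\quad\lambda_-^{-1}=A^\#-Bu_1,\quad\lambda_+^{-1}=A-B^\#v_1. \]
All four numbers have modulus at most $3|A|$. Therefore $e^{|h|}=\max\{|\lambda_+/\lambda_-|,|\lambda_-/\lambda_+|\}\leq9|A|^2$. On $\mathcal O_-$ apply the same argument to $G^{-1}$, whose upper left entry is $A^\#$.
\end{proof}

Call a function $Z$ \emph{admissible} if it is continuous on $\Hc$ and holomorphic in $\Hp$, if $Z-\theta$ is bounded, and if
\begin{equation}\label{lattice}
\xi\in\R\ \text{ and }\ \re Z(\xi)\in2\pi\Z\qquad\Longrightarrow\qquad\im Z(\xi)=0.
\end{equation}
The key observation is that $W$ is an average of admissible functions. For $\tau=(\alpha,\beta)\in[0,2\pi)^2$, put
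\[ Z_\tau=W+\alpha-\beta-i\log\frac{1-e^{-i\alpha}u_0}{1-e^{i\alpha}v_0}+i\log\frac{1-e^{-i\beta}u_1}{1-e^{i\beta}v_1}, \]
where each logarithm is a difference of two principal values. We denote the average over $\tau$ by $\mathbb E$.

\begin{lemma}\label{lm:family}
Each $Z_\tau$ is admissible, and a point $z\in\Hp$ lies in $\mathcal Z$ if and only if $Z_\tau(z)\in2\pi\Z$ for some $\tau$. At every point of $\Hc$,
\begin{equation}\label{average}
|\re Z_\tau-P|<4\pi,\qquad\mathbb EZ_\tau=W,\qquad\mathbb Ee^{|\im Z_\tau-h|/4}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{weyl} and \eqref{defW}, $Z_\tau-\theta$ is bounded. By \eqref{conjugacy},
\[ e^{iZ_\tau}=\frac{e^{iW}\mu_0(e^{i\alpha})}{\mu_1(e^{i\beta})}=\frac{\mu_1(\gamma_z(e^{i\alpha}))}{\mu_1(e^{i\beta})}. \]
So $Z_\tau(z)\in2\pi\Z$ exactly when $\gamma_z(e^{i\alpha})=e^{i\beta}$, which gives the description of $\mathcal Z$. For real $z$, the numerator and the denominator of the last fraction lie on the circle $\mu_1(\partial\D)$, which surrounds the origin. If their quotient is positive, they lie on the same ray from the origin, so they are equal. This is \eqref{lattice}.

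The first two claims in \eqref{average} hold because, for $|\zeta|<1$, the function $\log(1-e^{i\alpha}\zeta)$ has imaginary part in $(-\frac\pi2,\frac\pi2)$ and mean zero in $\alpha$. The third follows from the Cauchy--Schwarz inequality, since $e^{|\log|1-\zeta||}\leq4|1-\zeta|^{-1}$ and $\int_0^{2\pi}|1-e^{i\alpha}\zeta|^{-1/2}\dd\alpha\lesssim1$.
\end{proof}

On the lines $\re w\in2\pi\Z$, an admissible function behaves like a real polynomial of degree $d$.

\begin{lemma}\label{lm:valence}
Let $Z$ be admissible and $\ell\in2\pi\Z$.
\begin{itemize}
\item[(a)] For every $t>0$, the equations $Z=\ell+it$ and $Z=\ell-it$ have together exactly $d$ solutions in $\Hp$. The equation $Z=\ell$ has at most $d$ solutions in $\Hp$.
\item[(b)] If $z_0\in\Hp$ and $Z(z_0)=\ell$, then there is a path $\Gamma\colon\R\to\Hp$ with $\Gamma(0)=z_0$ and $Z(\Gamma(t))=\ell+it$. As $t\to\pm\infty$, it tends to infinity in two different directions from the list $\frac{(2j-1)\pi}{2d}$, $1\leq j\leq d$.
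\end{itemize}
\end{lemma}

\begin{proof}
(a) The map $Z$ is proper on $\Hc$, and by \eqref{lattice} neither equation has a real solution. By the argument principle, the number of solutions of each is independent of $t>0$. For $t>\sup|Z-\theta|$, Rouch\'e's theorem on a large half-disc allows us to replace $Z$ by $\theta$. Since $\theta$ is real, the solutions of $\theta=\ell-it$ in $\Hp$ are the conjugates of the solutions of $\theta=\ell+it$ in the lower half-plane. So the total is $d$. The last claim follows by letting $t\to0$.

(b) Locally in $\Hp$, the proper map $Z$ is conjugate to a power. So each half of the line $\ell+i\R$ can be lifted from $z_0$ for as long as the lift does not approach $\R$, and by \eqref{lattice} it never does. Along the lift $|z|\to\infty$ while $\re\theta$ stays bounded. Hence $\cos(d\arg z)\to0$, and $\arg z$ converges to one of the listed directions. The direction determines the eventual sign of $\im\theta$, which is different at the two ends.
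\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:few}]
Let $t$ be a stationary value. Take a component as in the definition and a point $z_0\in\mathcal Z$ in it. Lemmata~\ref{lm:family} and~\ref{lm:valence}(b) provide a path $\Gamma_t$ through $z_0$, on which $|P-P(z_0)|<8\pi$ by \eqref{average}. The union $X_t$ of the component and the path is path connected, meets $\R$, and lies in $\{|P-t|<130\}$.

Suppose that $t,t'$ are stationary values with $|t-t'|>260$, and that $\Gamma_t$ and $\Gamma_{t'}$ have the same pair of directions. Then $X_t$ and $X_{t'}$ are disjoint. Choose a ray in a direction strictly between the two, starting so far out that it misses both paths. Each of $\Gamma_t$ and $\Gamma_{t'}$ separates this ray from $\R$. Follow any path in $\Hc$ from the ray to $\R$ until it first meets $\Gamma_t\cup\Gamma_{t'}$, say at a point of $\Gamma_t$, and then continue to $\R$ inside $X_t$. We have joined the ray to $\R$ without meeting $\Gamma_{t'}$, a contradiction.

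So a set of stationary values with mutual distances greater than $260$ has at most $\binom d2$ elements. Every stationary value is within $260$ of a maximal such set.
\end{proof}

The next lemma turns the count into estimates. For an admissible $Z$, a number $\ell\in2\pi\Z$, and $m\geq1$, let
\[ \mathcal R_m=\{w\in\mathbb C:|\re w-\ell|<8\pi,\ |\im w|<m\}, \]
and let $\mathcal K_m$ be the union of the components of $Z^{-1}(\mathcal R_m)\subset\Hc$ that meet $\R$. The implicit constants below do not depend on $\sup|Z-\theta|$.

\begin{lemma}\label{lm:counting}
With this notation,
\begin{itemize}
\item[(a)] $\eta\lesssim m^{1/d}$ on $\mathcal K_m$,
\item[(b)] $\iint_{\mathcal K_m}|Z'|^2\,\eta\dd\mathcal A\lesssim m^2$,
\item[(c)] the set $\{\xi\in\R:|\re Z(\xi)-\ell|\leq6\pi,\ |\im Z(\xi)|\leq m\}$ has measure $\lesssim m^2$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to prove the three bounds for $Z(\cdot+i\delta)$, uniformly in $\delta>0$. Indeed, if $z\in\mathcal K_m$ and $\im z>\delta$, then $z-i\delta$ lies in the corresponding set for the shifted function. So (a) and (b) follow by letting $\delta\to0$, and (c) follows by applying the shifted bound to a slightly larger rectangle, as the proof below permits. We rename the shifted function $Z$. It is holomorphic in a neighbourhood of $\Hc$, and $Z(z)=\pm z^d(1+o(1))$ at infinity. We no longer have \eqref{lattice}, but the upper bounds of Lemma~\ref{lm:valence}(a) now hold in $\Hc$. By Rouch\'e's theorem, $Z=w$ also has at most $d$ solutions whenever $|\im w|$ is large enough.

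(a) Consider a component of $\mathcal K_m$. After a horizontal translation it contains $0$. Let it also contain a point of modulus $r_0>0$. We show that $r_0\lesssim m^{1/d}$. On the component, $|Z-\ell|<\rho_0:=m+100$.

For all $\rho>\rho_0$ outside a countable set, the level set $\{z\in\Hc:|Z-\ell|=\rho\}$ is a finite disjoint union of smooth closed curves in $\Hp$ and of crosscuts of $\Hp$ transversal to $\R$. It meets $(0,\infty)$ an odd number of times. So one of the crosscuts, say $\Gamma_\rho$, has its endpoints on opposite sides of $0$. It encloses the component, and therefore contains a point of modulus at least $r_0$.

Along $\Gamma_\rho$ we have $Z=\ell+\rho e^{it}$, where $t$ runs strictly monotonically through an interval of some length $\Theta(\rho)$. We claim that
\begin{equation}\label{angle}
\Theta(\rho)\leq\pi d+24\rho^{-\frac12}.
\end{equation}
For $t_0\in(0,\pi)$, let $n(t_0)$ be the number of parameters $t$ with $t\equiv\pm t_0\pmod{2\pi}$. Then $\int_0^\pi n=\Theta(\rho)$. The function $n$ is constant on each of at most three open intervals that fill $(0,\pi)$ up to their endpoints, and its values on them differ by at most $2$. By Lemma~\ref{lm:valence}(a), $n(t_0)\leq d$ whenever $\rho\cos t_0\in2\pi\Z$. Every open subinterval of $(0,\pi)$ of length $\epsilon\geq6\rho^{-1/2}$ contains such a point, because $\rho(1-\cos\epsilon)\geq2\rho\epsilon^2/\pi^2>2\pi$. Since $\rho>100$, at least one of the intervals is that long. Hence $n\leq d$, except on at most two intervals shorter than $6\rho^{-1/2}$, where $n\leq d+2$. This proves \eqref{angle}.

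Define a metric by $\sigma(z)=2\pi/r_0$ for $|z|\leq r_0$ and $\sigma(z)=1/|z|$ for $|z|>r_0$. Then $\int_{\Gamma_\rho}\sigma\,|{\rm d}z|\geq\pi$. Indeed, if $\Gamma_\rho$ stays in $\{|z|\geq r_0/2\}$, then $\sigma\geq1/|z|$ on it, and $\arg z$ changes by $\pi$. Otherwise it has length at least $r_0/2$ inside $\{|z|\leq r_0\}$. By the Cauchy--Schwarz inequality,
\[ \pi^2\leq\Theta(\rho)\int_{\Gamma_\rho}\sigma^2\,\frac{|Z-\ell|}{|Z'|}\,|{\rm d}z|. \]
Divide by $\rho\,\Theta(\rho)$ and integrate over $\rho_0<\rho<R$. For large $R$, all the crosscuts lie in $\{|z|\leq2R^{1/d}\}$. So the coarea formula gives
\[ \pi^2\int_{\rho_0}^R\frac{{\rm d}\rho}{\rho\,\Theta(\rho)}\leq\iint_{\Hp\cap\{|z|\leq2R^{1/d}\}}\sigma^2\dd\mathcal A=2\pi^3+\pi\log\frac{2R^{1/d}}{r_0}. \]
By \eqref{angle}, the left-hand side is at least $\frac\pi d\log(R/\rho_0)-C$, with $C$ absolute. The terms containing $R$ cancel, and we are left with $r_0\lesssim\rho_0^{1/d}\lesssim m^{1/d}$.

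(b) For $w\in\mathcal R_m$, consider the counting function
\[ N_m(w)=\sum_{z\in\mathcal K_m,\ Z(z)=w}\im z. \]
Fix $w_0\in\mathcal R_m$ and small discs around the solutions of $Z=w_0$ in $\mathcal K_m$. For $w$ near $w_0$, the value $N_m(w)$ is the sum of $\max\{\im z,0\}$ over all solutions of $Z=w$ in these discs. Hence $N_m$ is continuous and subharmonic. Put $L=24\pi$ and
\[ \mathcal M(m)=\sup_{\mathcal R_m}N_{m+L}. \]
The number of solutions of $Z=w$ is bounded on the strip $|\re w-\ell|\leq8\pi$, by compactness and the remark on large $|\im w|$. So by (a), $\mathcal M(m)=O(m^{1/d})$, with a constant that may depend on $Z$. We now remove this dependence.

The vertical sides of $\mathcal R_{m+L}$ lie on lines $\re w\in2\pi\Z$. Near each point of these sides, $Z=w$ has at most $d$ solutions in $\Hc$, so that $N_{m+L}\leq Cm^{1/d}$ there by (a), with $C\lesssim1$. On all of $\mathcal R_{m+L}$ we have $N_{m+L}\leq N_{m+2L}\leq\mathcal M(m+L)$. The harmonic function
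\[ \frac{\cos\big((\re w-\ell)/(8\pi)\big)\,\cosh\big(\im w/(8\pi)\big)}{\cos1\,\cosh\big((m+L)/(8\pi)\big)} \]
is positive on $\mathcal R_{m+L}$, at least $1$ on its horizontal sides, and at most $(\cos1\cosh3)^{-1}<\frac12$ on $\mathcal R_m$. By the maximum principle,
\[ \mathcal M(m)\leq Cm^{\frac1d}+\tfrac12\mathcal M(m+L). \]
Iterating, and using the polynomial growth of $\mathcal M$, we get $\mathcal M(m)\lesssim m^{1/d}$. In particular $N_m\lesssim m^{1/d}$ on $\mathcal R_m$, and a change of variables gives
\[ \iint_{\mathcal K_m}|Z'|^2\,\eta\dd\mathcal A=\iint_{\mathcal R_m}N_m\dd\mathcal A\lesssim m^{1+\frac1d}\leq m^2. \]

(c) Take a smooth $\varphi\geq0$, compactly supported in $\mathcal R_{m+2}$, with $|\Delta\varphi|\lesssim1$ and $\varphi=1$ on $\{|\re w-\ell|\leq7\pi,\ |\im w|\leq m+1\}$. The function $\varphi(Z)\one_{\mathcal K_{m+2}}$ is smooth and compactly supported in $\Hc$, and it equals $\varphi(Z)$ on $\R$. By \eqref{green} and (b),
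\[ \int_\R\varphi(Z)\dd\xi=\iint_{\mathcal K_{m+2}}(\Delta\varphi)(Z)\,|Z'|^2\,\eta\dd\mathcal A\lesssim m^2. \]
Fatou's lemma carries this bound over to the original function as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:sublevel}]
Write $\mathcal K_m^{\tau,\ell}$ for the set $\mathcal K_m$ associated with $Z_\tau$ and $\ell\in2\pi\Z$. We first show that, for every $\tau$ and $m\geq1$,
\begin{equation}\label{access}
z\in\mathcal V,\quad|P(z)-\ell|\leq2\pi,\quad|\im Z_\tau(z)|<m\qquad\Longrightarrow\qquad z\in\mathcal K_m^{\tau,\ell}.
\end{equation}
By \eqref{average}, $Z_\tau(z)\in\mathcal R_m$. Let $\mathcal E$ be the component of $Z_\tau^{-1}(\mathcal R_m)$ containing $z$. On $\mathcal E$ we have $|P-P(z)|<14\pi<50$. So $\mathcal E$ lies in the component of $\{|P-P(z)|<100\}$ containing $z$. That component meets $\R$, and $P(z)$ is not a stationary value, so $\mathcal E\cap\mathcal Z=\emptyset$. If $\mathcal E$ did not meet $\R$, then $Z_\tau\colon\mathcal E\to\mathcal R_m$ would be proper and open, hence surjective. It would take the value $\ell$, and by Lemma~\ref{lm:family} the set $\mathcal E$ would meet $\mathcal Z$. This proves \eqref{access}.

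We have also shown that each $z\in\mathcal V$ can be joined to $\R$ by a path along which $|P-P(z)|<50$. Consequently, a connected relatively open set on which $P$ avoids $S$ and oscillates by less than $50$ is either contained in $\mathcal V$ or disjoint from it. So $\mathcal V$ is a union of components of $\{P\notin S\}$.

Given $z\in\mathcal V$, use \eqref{average} to choose $\tau$ with $|\im Z_\tau(z)-h(z)|\lesssim1$. Then \eqref{height} follows from \eqref{access} and Lemma~\ref{lm:counting}(a), with $m=|\im Z_\tau(z)|+1$.

Finally, given $I$, choose $\ell\in2\pi\Z$ within $2\pi$ of every point of $I$. If $P\in I$, then $|\re Z_\tau-\ell|<6\pi$. Split according to $m-1\leq|\im Z_\tau|<m$ for $m=1,2,\ldots$, and use \eqref{access} and Lemma~\ref{lm:counting}(b),(c). For every $\tau$, this gives
\begin{equation}\label{eachtau}
\int_{\R\cap\{P\in I\}}e^{-|\im Z_\tau|/4}\dd\xi+\iint_{\mathcal V\cap\{P\in I\}}e^{-|\im Z_\tau|/4}\,|Z_\tau'|^2\,\eta\dd\mathcal A\lesssim\sum_{m\geq1}m^2e^{-m/4}\lesssim1.
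\end{equation}
Put $e_\tau=|\im Z_\tau-h|/4$. We have $W'=\mathbb EZ_\tau'$, so \eqref{average} and the Cauchy--Schwarz inequality yield
\[ 1\leq\mathbb Ee^{e_\tau}\,\mathbb Ee^{-e_\tau}\lesssim\mathbb Ee^{-e_\tau},\qquad|W'|^2\leq\mathbb Ee^{e_\tau}\,\mathbb E\big(e^{-e_\tau}|Z_\tau'|^2\big)\lesssim\mathbb E\big(e^{-e_\tau}|Z_\tau'|^2\big). \]
Since $e^{-|h|/4}e^{-e_\tau}\leq e^{-|\im Z_\tau|/4}$, averaging \eqref{eachtau} over $\tau$ proves \eqref{sublevel}.
\end{proof}

\end{document}
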